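\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathscr{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\gp}{\mathrm{gp}}
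\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{The Gamma conjecture for toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction.}

This paper continues the study of toric degenerations begun by Gross and
Siebert in \cite{GS1},\cite{GS2}. Its subject is the integral structure on
the cohomology of the resulting Calabi-Yau manifolds, and their periods.

The starting point of that program is an integral affine manifold with
singularities $B$, together with a polyhedral decomposition $\P$. These
define a log Calabi-Yau space $X_0^\dagger$, which is the central fibre of
a family $X_t$ of Calabi-Yau varieties \cite{GS3}. The discrete Legendre
transform gives a second family, with general fibre $\check X$ and a class
$L\in H^2(\check X,\ZZ)$ coming from a polarization. The main theorem of
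\cite{GS2} computes the Hodge groups of $X_t$ on $B$, and shows that $X_t$
and $\check X$ have mirror Hodge numbers. The filtrations and the
Gauss-Manin connection in the limit are found there as well. All of this
takes place over a field. The lattice is left undetermined
(\cite{GS2}, Remark~5.7), and periods cannot be computed without it.

Mirror symmetry predicts the answer. The lattice should be the topological
$K$-theory of $\check X$, and the period of the holomorphic volume form over
the cycle corresponding to $E\in K^0(\check X)$ should be asymptotic to
\[
\int_{\check X}t^{-L}\,\hG_{\check X}\,(2\pi\ii)^{\deg/2}\ch(E).
\]
Here $\hG_{\check X}=\prod\Gamma(1+\delta)$, the product running over the
Chern roots. This is the \emph{Gamma conjecture}. It goes back to Hosono
\cite{Ho}, Iritani \cite{Ir1} and Katzarkov-Kontsevich-Pantev \cite{KKP};
we use the formulation of \cite{AGIS}.

For complete intersections in toric varieties, Iritani \cite{Ir2} proved
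results of this kind for classes restricted from the ambient space.
Abouzaid, Ganatra, Iritani and Sheridan \cite{AGIS} gave a tropical proof
for ambient line bundles on Batyrev's hypersurfaces, and stated the case of
Gross-Siebert mirror pairs as an open problem. See Yamamoto \cite{Ya} for
further cycles in hypersurfaces. For general toric degenerations, Ruddat and
Siebert \cite{RS} computed the periods over tropical $1$-cycles. These are
mirror to curves, and the Gamma class does not enter them. The isomorphism of
integral $K$-theories is itself conjectured by Treumann \cite{Tr}.

Two difficulties stand in the way of a general result. First, duality of
torus fibrations breaks down at the singular fibres, so it is not clear which
cycle should correspond to a given $E$. Second, the known proofs obtain the
Gamma class from the divisors of an ambient toric variety, and a general
toric degeneration has no ambient variety. We overcome both.

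\begin{theorem}\label{main}
Suppose $(B,\P)$ and its Legendre dual satisfy the hypotheses of
\cite{GS2}, Theorem~3.21, and that $B$ is spin, of dimension $n$. Let
$X_t$, $\check X$ be smoothings of the associated log Calabi-Yau spaces with
trivial gluing data, with $t>0$ small, and let $\Omega_t$ be the normalized
holomorphic volume form. Then
\begin{enumerate}
\item The Fourier-Mukai transform between dual tori extends to an isomorphism
\[
\Phi:K^{*}(X_t)\longrightarrow K^{*+n}(\check X).
\]
\item Write $\Phi_\CC=\ch\circ\Phi\circ\ch^{-1}$. Then
\[
\Phi_\CC[\Omega_t]=(2\pi\ii)^{n-\deg/2}\big(t^{L}\,\hG_{\check X}^{-1}\big)
+O(t|\log t|^n).
\]
\item (Gamma conjecture) The transpose of $\Phi$ gives an isomorphism
$E\mapsto C_E$ from $K^0(\check X)/\tors$ to the $K$-homology
$K_n(X_t)/\tors$, and for every $E$,
\[
\int_{C_E}\Omega_t=\int_{\check X}t^{-L}\,\hG_{\check X}\,
(2\pi\ii)^{\deg/2}\ch(E)+O(t|\log t|^n).
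\]
If $n=3$ and $b_1(X_t)=0$, the $C_E$ run through all of
$H_3(X_t,\ZZ)/\tors$.
\end{enumerate}
\end{theorem}

The hypotheses are spelled out below. The first says that both smoothings
are manifolds rather than orbifolds. It is the hypothesis under which
\cite{GS2} obtains the exchange of Hodge numbers, and for $n\le3$ it follows
from positivity and simplicity. The spin condition holds whenever
$H^1(B,\ZZ/2)=H^2(B,\ZZ/2)=0$, for instance for spheres of dimension at least
three. The correspondence $E\mapsto C_E$ is topological. We do not construct
Lagrangian representatives, and we do not compare $\Phi$ with homological
mirror symmetry.

We now describe the contents. In \S1 we rewrite the monodromy of $B$ in
terms of a self-dual system of lattices. In \S2 we use these lattices to
build two models of $X_t$. One is the Kato-Nakayama space, studied in this
setting in \cite{NO},\cite{Ar},\cite{RZ}. The other is obtained from Cox's
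construction \cite{Cox}. It is smooth even over the log singular locus, and
so carries the tangent bundle and differential forms.

\S3 constructs $\Phi$. The singular fibres which appear there are modelled on
those of Gross \cite{Gr} and Ruddat-Zharkov \cite{RZ}. We show that the
$K$-theory of such a fibre is a homotopy colimit of the $K$-theories of
groups $V/G$, with $G$ a closed subgroup of a vector space $V$. Mirror
symmetry replaces each $G$ by its annihilator. The comparison is then
Connes' Thom isomorphism, whose use for T-duality of torus bundles is due to
Mathai and Rosenberg \cite{MR}.

\S4 computes the Chern character of $\check X$ from ``Chern roots'' which
exist only locally on $B$. In \S5 the same roots appear in the periods. As in
\cite{AGIS}, the Gamma function measures the error made in replacing
$\log\sum e^{u_j}$ by $\max u_j$. We make this local by writing the real
hypersurface as a signed average of tropical ones. Finally, there is no need to
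integrate $\Omega_t$ over every cycle. We integrate every logarithmic
class over one well-chosen cycle, and recognize that cycle as the Poincar\'e
dual of $\Omega_t$.

\section*{Notational summary}

We use the language of \cite{GS1},\cite{GS2}; numbers in \cite{GS2} refer to
the arXiv version. Throughout, $B$ is a closed connected oriented integral
affine manifold with singularities, of dimension $n$. The decomposition $\P$
is toric, positive and simple, its cells do not self-intersect, and
$\varphi$ is a strictly convex multi-valued integral piecewise linear
function. Vertices are written $v,w$ and maximal cells $\sigma$. Their
lattices of integral tangent vectors are $\Lambda_v,\Lambda_\sigma$. The
stratum of $X_0=X_0(B,\P,1)$ belonging to $\tau\in\P$ is $X_\tau$, and $Z$ is
the log singular locus. We identify the non-negative part of $X_\tau$ with
the dual polytope $\check\tau$. Objects attached to the Legendre dual carry a
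check, and $L$ is the first Chern class of the line bundle on $\check X_0$
defined by the polytopes of $\P$.

Each $\tau$ has monodromy polytopes $\Delta_a,\check\Delta_a$. A vertex
$v\in\tau$ selects a vertex $\delta_a(v)$ of $\Delta_a$. A maximal cell
$\sigma\supseteq\tau$ selects the vertex $n_a(\sigma)$ of $\check\Delta_a$
which is minimal on the tangent cone of $\sigma$ along $\tau$. We assume that the
Cayley polytopes of the $\Delta_a$ and of the $\check\Delta_a$ are standard
simplices for all $\tau$. We call $B$ \emph{spin} if the bundle $V$ of
\S\ref{base} is spin. Away from a neighbourhood of the discriminant, $V$ is the
tangent bundle.

A \emph{smoothing} is a proper flat analytic family $f:\X\to D$ over a disc,
inducing the log structure $X_0^\dagger$, such that the charts of
\cite{GS2}, Theorem~2.6 extend locally to isomorphisms over $D$ with the
toric models. Formal deformations of this kind are constructed in
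\cite{GS3} (see \cite{GS2}, Corollary~2.18) and \cite{FFR}. They are made
analytic in \cite{RS},\cite{FFR}, and Artin approximation gives the local
isomorphisms. We shall quote three results.

\smallskip
(A) \emph{The log structure} (\cite{GS2}, proofs of Lemma~3.13 and
Theorem~5.5). Let $v,v'\in\tau\subseteq\sigma$. The monomials $z_v^q$ of $X_v$
define sections of $\M^\gp$ on $X_\tau\setminus Z$. Identifying lattices
through $\sigma$,
\[
z_v^q=z_{v'}^q\,t^{\langle q,v'-v\rangle}
\prod_a f_{a,\sigma}^{\langle q,\delta_a(v')-\delta_a(v)\rangle},\qquad
f_{a,\sigma}=\sum_{n\text{ a vertex of }\check\Delta_a}z^{n-n_a(\sigma)}.
\]

(B) \emph{Hodge theory.} Let $\Omega^\bullet$ be the push-forward of the
relative log de Rham complex from $\X\setminus Z$. The sheaves
$R^qf_*\Omega^p$ and $\shH^k=R^kf_*\Omega^\bullet$ are free near $0$ and
commute with base change (\cite{GS2}, \S4, with the correction in \cite{FFR},
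Theorem~1.10). The Gauss-Manin connection has a logarithmic pole with
nilpotent residue (\cite{GS2}, Theorem~5.1). On $X_0$, the complex
$\Omega^\bullet$ has a barycentric resolution. Its term for a flag
$\tau_0\subsetneq\dots\subsetneq\tau_q$ is a subsheaf of
$\bigwedge\Lambda_v^*\otimes\O_{X_{\tau_q}}$, for any $v\in\tau_0$. Every class
is represented by a cocycle of constant, monodromy invariant forms, and
$H^n(X_0,\O)=H^n(B,\CC)$ (\cite{GS2}, Theorems~3.9, 3.21 and 3.26). The sheaf
$\Omega^n$ is trivial. We let $\Omega_t$ be any generator which restricts on
$X_0$ to the form $\dlog z_1\wedge\dots\wedge\dlog z_n$ given by the
orientation.

(C) \emph{Rounding.} The map of Kato-Nakayama spaces $\X^{\log}\to D^{\log}$
is a topological fibre bundle. This is \cite{NO}, Theorem~5.1, since $f$ is
proper, exact and relatively smooth. We write $X$ for the fibre over the
point $t=0$, $\arg t=0$, and identify it with $X_t$ for $t>0$.

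\smallskip
$K$-theory of a locally compact space always has compact supports, and
$K(\cdot)$ without a degree is the $K$-theory spectrum. Differential forms
are piecewise smooth, and partitions of unity on $B$ are piecewise linear.

\section{Lattices along the discriminant}

\subsection{Intervals and branches}

\begin{construction}
An \emph{interval} is a pair $\alpha=[\tau_1,\tau_2]$ of cells with
$\tau_1\subseteq\tau_2$. Its \emph{vertices} are those of $\tau_1$, and its
\emph{maximal cells} are those containing $\tau_2$. We write
$\alpha\le\beta=[\tau_1',\tau_2']$ if $\tau_1'\subseteq\tau_1$ and
$\tau_2\subseteq\tau_2'$. Larger intervals see less monodromy.

For each pair $\Delta_a,\check\Delta_a$ of monodromy polytopes of $\tau_1$,
let $\{\delta_i\}_{i\in I_a}$ and $\{n_j\}_{j\in J_a}$ be the values of
$\delta_a$ and $n_a$ on the vertices and maximal cells of $\alpha$. Write
$i_a(v)$ and $j_a(\sigma)$ for the corresponding \emph{labels}. We call $a$ a
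\emph{branch} of $\alpha$ if $|I_a|,|J_a|\ge2$, and let $\Br(\alpha)$ be the
set of branches. Only labels of branches will be used. An interval
$\beta\ge\alpha$ determines non-empty subsets $I_a(\beta)\subseteq I_a$ and
$J_a(\beta)\subseteq J_a$. By simplicity, the branches of $\beta$ are those
branches of $\alpha$ for which neither subset is a singleton. We say that the
others \emph{die} in $\beta$.

Choose a vertex $v_0$ and a maximal cell $\sigma_0$ of $\alpha$. Put
$\Lambda=\Lambda_{v_0}=\Lambda_{\sigma_0}$, and translate so that
$\delta_a(v_0)=0$ and $n_a(\sigma_0)=0$. Define
\[
N_\alpha=\Lambda\oplus\bigoplus_{a\in\Br(\alpha)}\ZZ\epsilon_a,\qquad
e_i=(-\delta_i,\epsilon_a)\in N_\alpha,\qquad
m_j=(n_j,\epsilon_a^*)\in M_\alpha:=N_\alpha^*,
\]
for $i\in I_a$, $j\in J_a$. \qed
\end{construction}

\begin{lemma}\label{lattice}
These data do not depend on $v_0,\sigma_0$, and have the following properties.
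\begin{enumerate}
\item $m_j(e_i)$ is $1$ if $i,j$ belong to the same branch and $0$ otherwise.
The $e_i$ are part of a basis, and so are the $m_j$.
\item $\Lambda_\sigma=\bigcap_a\ker m_{j_a(\sigma)}$ and
$\Lambda_v=N_\alpha/\langle e_{i_a(v)}\rangle_a$. The composition
$\Lambda_\sigma\to\Lambda_v$ is parallel transport.
\item For $\beta\ge\alpha$, one obtains $N_\beta$ as follows. For each dying
branch, divide by $e_i$ if $I_a(\beta)=\{i\}$, or pass to $\ker m_j$ if
$J_a(\beta)=\{j\}$. When both apply, they agree.
\item The data for the interval $[\check\tau_2,\check\tau_1]$ of the Legendre
dual are $(M_\alpha,m_j,e_i)$.
\end{enumerate}
\end{lemma}

\proof (1) is the standard simplex hypothesis. For (2), identify each
$\Lambda_v$ with $\Lambda$ through $\sigma_0$, and each $\Lambda_\sigma$ with
$\Lambda$ through $v_0$. Composing the monodromies along an edge path from
$v_0$ to $v$, we find that parallel transport $\Lambda_\sigma\to\Lambda_v$ is
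\[
x\longmapsto x-\sum_a\langle n_a(\sigma),x\rangle\delta_a(v).
\]
This is $x\mapsto(x,-\sum_a\langle n_a(\sigma),x\rangle\epsilon_a)$ followed
by the quotient map.

The $\Lambda_\sigma$ span $N_\alpha$, which injects into
$\bigoplus\Lambda_v$. So $N_\alpha$ is the image of
$\bigoplus\Lambda_\sigma\to\bigoplus\Lambda_v$, and (1), (2) determine the
$e_i,m_j$ up to one sign for each branch. The sign is fixed by asking
$e_{i_a(v)}-e_{i_a(v')}$ to point from $v$ to $v'$ along edges. This proves
independence. We get (3) by choosing $v_0,\sigma_0$ in $\beta$.

The Legendre transform transposes the maps $\Lambda_\sigma\to\Lambda_v$. We
identify its tangent lattice with $\Lambda^*$ by placing the vertex
$\check\sigma$ at $d\varphi|_\sigma$. For adjacent cells, both
$m_{j_a(\sigma)}-m_{j_a(\sigma')}$ and $d\varphi|_{\sigma'}-d\varphi|_\sigma$
are non-negative on $\sigma'$. So the signs agree, proving (4). \qed

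\medskip
Let $A_a$ be spanned by the differences of the $e_i$, $i\in I_a$, and
$\check A_a$ by the differences of the $m_j$, $j\in J_a$. Let
$C_\alpha=\bigcap_j\ker m_j$, the lattice of monodromy invariant vectors. It
contains the $A_a$ and the integral vectors tangent to $\tau_2$, and it grows
with $\alpha$. By (1) there is a splitting
\begin{equation}\label{split}
\Lambda=\bigoplus_aA_a\oplus\Lambda'\oplus\bigoplus_a\check A_a^*,\qquad
C_\alpha=\bigoplus_aA_a\oplus\Lambda'.
\end{equation}
Fix a vertex $v_\alpha$ of each $\alpha$. Formula (A) says that the
$z_{v_\alpha}^q$ and the $f_{a,\sigma}$ generate a group of sections $z^p$,
$p\in M_\alpha$, of $\M^\gp$ on $X_{\tau_2}\setminus Z$. It contains all
$z_v^q$, $v\in\tau_1$, up to powers of $t$. Here
$z^{m_j}=z^{n_j-n_a(\sigma)}/f_{a,\sigma}$, so that
\begin{equation}\label{pants}
\sum_{j\in J_a}z^{m_j}=1.
\end{equation}

\subsection{The base}\label{base}

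The order complex of the set of intervals is a subdivision of $B$. The
interval $[\tau_1,\tau_2]$ sits half way between the two barycentres. Let
$\lambda_\alpha$ be the barycentric coordinates, and put
\[
B_\alpha=\{\lambda_\alpha\ge1/(n+2)\}.
\]
These sets cover $B$. An intersection $B_c=\bigcap_{\alpha\in c}B_\alpha$ is
contractible if $c$ is a chain, and empty otherwise. Write $\alpha_c$ for the
largest element of a chain $c$, and $\alpha(b)$ for the smallest $\alpha$ with
$b\in B_\alpha$. Then $\alpha(b')\ge\alpha(b)$ for $b'$ near $b$. We
abbreviate $I_a(\alpha(b))$ and $J_a(\alpha(b))$ to $I_a(b)$ and $J_a(b)$. The
sets
\[
U_\alpha=\{b\mid\lambda_\alpha(b)>0,\ \alpha\le\alpha(b)\}
\]
form an open cover, and two of them meet only if the intervals are
comparable. Choose a subordinate partition of unity $\chi_\alpha$. The sets
$U'_\alpha=U_\alpha\setminus\bigcup_{\gamma<\alpha}\operatorname{supp}\chi_\gamma$
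still cover $B$.

Choose also partitions of unity $\mu_v$ and $\check\mu_\sigma$, such that on
$B_\alpha$ only vertices and maximal cells of $\alpha$ have non-zero weight.
This is possible because the $B_\alpha$ are closed and those containing a
given point form a chain. On $B_\alpha\cup U_\alpha$ put
\[
e_a(b)=\sum_v\mu_v(b)e_{i_a(v)},\qquad
m_a(b)=\sum_\sigma\check\mu_\sigma(b)m_{j_a(\sigma)}
=:\sum_{j\in J_a}\check\mu_j(b)m_j,
\]
and
\[
V_b=N_{\alpha,\RR}/\langle e_a(b)\rangle_a\cong\bigcap_a\ker m_a(b).
\]
By Lemma~\ref{lattice} these spaces form a vector bundle $V$ on $B$, and the
corresponding bundle for the Legendre dual is $V^*$.

\begin{lemma}\label{pontryagin}
The real Pontryagin classes of $V$ vanish.
\end{lemma}

\proof A maximal cell $\sigma$ of $\alpha$ trivializes $V$ on $U_\alpha$ as
$\Lambda_{\sigma,\RR}$. Average these flat connections using the
$\chi_\alpha$. Near a given point, let $\alpha$ be the smallest interval
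involved. All the connections preserve $C_{\alpha,\RR}$, and they induce the
same flat connections on it and on the quotient. So the curvature is
nilpotent. \qed

\subsection{Forms on $B$}

Let $\shC$ be the sheaf on $B$ with stalks $C_{\alpha(b)}$. Let $\Xi$ be the
sheaf whose stalk at $b$ consists of the elements of $\bigwedge\Lambda_v^*$
invariant under the monodromy of $\alpha(b)$, for any vertex $v$ of
$\alpha(b)$. A \emph{$\shC$-form} is a complex differential form on $B$ with
coefficients in $\bigwedge\shC$, and a \emph{$\Xi$-form} is one with
coefficients in $\Xi$. Thus near $b$ the coefficients lie in the stalk at $b$.
The $\shC$-forms act on the $\Xi$-forms by contraction, written $g\cdot\xi$.
We write $\xi_0$ for the part of $\xi$ with scalar coefficients.

\begin{lemma}\label{evaluate}
Let $\alpha\le\alpha(b)$, and let $u$ be a function near $b$, possibly with
further parameters, with values in $N_{\alpha,\CC}$. Suppose that
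\begin{equation}\label{admissible}
\bigwedge_{j\in J_a(b)}dm_j(u)=0\quad\text{for every $a\in\Br(\alpha)$ with }
|I_a(b)|\ge2.
\end{equation}
Then substituting $du$ into the coefficients of a $\Xi$-form $\xi$ gives a
well-defined form $\xi(du)$ near $b$. It is closed if $\xi$ is.
\end{lemma}

\proof By Lemma~\ref{lattice},(3), $du$ descends to $N_{\alpha(b)}$. A vertex
$v$ embeds the coefficients in $\bigwedge M_{\alpha(b)}$, by
$q\mapsto q+\sum_a\langle q,\delta_a(v)\rangle\epsilon_a^*$. Invariance of a
coefficient means that its contraction with any element of $A_a$ is divisible
by the top exterior power of $\check A_a$. So two such embeddings differ by
multiples of the $\bigwedge_{j\in J_a(b)}m_j$, and these vanish on $du$. \qed

\medskip
Signs are such that $\xi(du+du')=(e^{du'}\cdot\xi)(du)$ when $du'$ has values
in $\shC\otimes\CC$.

\begin{construction}\label{roots}
For each $\alpha$ and each of its labels $j$, choose
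$\phi_j^\alpha\in N_\alpha$ with $m_{j'}(\phi_j^\alpha)=\delta_{jj'}$ for all
labels $j'$. On $U'_\alpha$, form the section
$\sum_\beta\chi_\beta\phi^\beta_j$ of $V$, summing over those $\beta\ge\alpha$
of which $j$ is a label. Let $\phi_j$ be its lift to $N_{\alpha,\RR}$
satisfying $m_a(b)(\phi_j)=\check\mu_j(b)$ if $j\in J_a$, and
$m_a(b)(\phi_j)=0$ otherwise. The definitions give two properties.
\begin{enumerate}
\item[(i)] If $|I_a(b)|\ge2$, then $m_{j'}(\phi_j)=\delta_{jj'}$ near $b$ for
all $j'\in J_a(b)$.
\item[(ii)] Let $\beta>\alpha$ and $j\in J_a$. On $U'_\alpha\cap U'_\beta$, if
$j$ is a label of $\beta$, the two versions of $\phi_j$ correspond. Otherwise
$\phi_j=\check\mu_je_a(b)$.
\end{enumerate}
By (i), $s_j:=d\phi_j$ descends to a closed $\shC$-form on $U'_\alpha$. These
are the local Chern roots. By (ii), on $U'_\alpha\cap U'_\beta$ a label dropped
from a surviving branch has $s_j=0$, and a dying branch has at most one
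non-zero $s_j$. Now put
\[
F_J(s)=\frac{\prod_{j\in J}\Gamma(1+s_j)}{\Gamma(1+\sum_{j\in J}s_j)}.
\]
Setting $s_j=0$ gives $F_{J\setminus j}$, and $F_{\{j\}}=1$. Hence
$F:=\prod_aF_{J_a}(s)$ is a closed $\shC$-form on all of $B$. Finally, the
functions $\phi_0=v_\alpha-\sum_\beta\chi_\beta v_\beta$ on the $U'_\alpha$
take values in $C_{\alpha,\RR}$ and differ by constants. So they define a
global closed $\shC$-form $s_0=d\phi_0$. \qed
\end{construction}

\section{The nearby fibre: local structure}

\subsection{The Kato-Nakayama space}

\begin{construction}
Let $\alpha=[\tau_1,\tau_2]$. For $j\in J_a$, the function
$r_j=|z^{n_j}|/\sum_{j'\in J_a}|z^{n_{j'}}|$ is continuous on $\check\tau_2$.
Consider the pairs $(r,\theta)\in\check\tau_2\times(N_\alpha\otimes\RR/\ZZ)$
with
\begin{equation}\label{phase}
\sum_{j\in J_a}r_je^{2\pi\ii m_j(\theta)}\in\RR_{\ge0}\quad\text{for all }a.
\end{equation}
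Wherever the $a$-th sum vanishes, divide by the subtorus generated by the
$e_i$, $i\in I_a$. Call the resulting compact space $S_\alpha$.

For $\beta=[\tau_1',\tau_2']\ge\alpha$, Lemma~\ref{lattice},(3) shows that
$S_\beta$ is obtained from the same pairs by requiring $r\in\check\tau_2'$ and
dividing only by the $e_i$ with $i\in I_a(\beta)$. So there are natural maps
$S_\beta\to S_\alpha$. Let $S$ be the colimit, and $S^h$ the homotopy colimit,
of the spaces $B_c\times S_{\alpha_c}$ over all non-empty chains $c$. The fibre
of $S\to B$ over $b$ is $S_{\alpha(b)}$. \qed
\end{construction}

\begin{proposition}\label{descent}
There are compatible maps $S_\alpha\to X$. The maps $S^h\to S\to X$ induce
isomorphisms in integral cohomology, and hence in $K$-theory.
\end{proposition}

\proof Let $x\in\Int X_\tau$. By the toric model, $\M_x^\gp$ is generated by
the units, by $t$, and by those $z^p$, $p\in M_{[\tau,\tau]}$, with $p(e_i)=0$
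whenever $i\in I_a$ and $f_{a,\sigma}(x)=0$. Together with \eqref{pants}, this
identifies $X$ with $S_{[\tau,\tau]}$ over $\Int X_\tau$.

For $\tau\supseteq\tau_2$, the part of $S_\alpha$ over $\Int\check\tau$ agrees
with that of $S_{[\tau_1,\tau]}$, and so maps to $S_{[\tau,\tau]}$. This
defines $S_\alpha\to X$. For a vertex $v$, the map
$S_{[v,v]}=\check v\times(\Lambda_v\otimes\RR/\ZZ)\to X$ is continuous. Indeed,
a section of $\M^\gp$ restricts on $X_v$ to a monomial times a power of $t$
times a unit, and the unit extends over the codimension two set $Z$. Since
$S_\alpha$ is a quotient of a closed subset of $S_{[v,v]}$, continuity follows
in general.

By the Vietoris-Begle theorem, it is enough to show that $S^h\to X$ and
$S^h\to S$ have contractible fibres. A fibre of either map is the homotopy
colimit of the fibres in the pieces. Consider a point of $X$ over
$\Int X_\tau$. The $B_c$ are contractible and $c\mapsto\alpha_c$ is homotopy
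cofinal. So we may take the homotopy colimit over the intervals with
$\tau_2\subseteq\tau$. The fibre in $S_{[\tau_1,\tau_2]}$ depends only on
$\tau_1$. The projection to $\tau_1$ is again homotopy cofinal, since the
intervals with $\tau'\subseteq\tau_1\subseteq\tau_2\subseteq\tau$ have a largest
element. Hence the homotopy colimit is the fibre for $\tau_1=\tau$, which is a
point. For a point of $S$ over $b$, the same argument gives the fibre in
$S_{\alpha(b)}$, again a point. \qed

\subsection{A smooth model}

\begin{construction}
Take a variable $\varpi_v$ for each vertex of $\P$. Let $\hat\X\to\X$ be the
relative spectrum of
\[
\Big(\bigoplus_{k=(k_v)}\O_\X\big({\textstyle\sum}k_vX_v\big)\varpi^k\Big)
\Big/\big(t\,{\textstyle\prod}\varpi_v^{-1}-1\big),
\]
with the $k_v$ integers. Consider the toric model at a point of $\Int X_\tau$.
There $\hat\X$ has as coordinates the $\varpi_v$, invertible for $v\notin\tau$,
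and the functions $z^p\prod_{v\in\tau}\varpi_v^{-\operatorname{ord}_{X_v}z^p}$.
The latter run through the monomials of the generic fibre of the model, which
is non-singular (\cite{GS2}, Proposition~2.2). So $\hat\X$ is a manifold, and
$\varpi$ is a submersion of relative dimension $n$. Where all $\varpi_v\ne0$,
its fibre is $X_t$ with $t=\prod\varpi_v$.

The preimage of $Z$ has codimension at least two. Hence sections of
$\Omega^\bullet$ pull back to forms with logarithmic poles along the
$\varpi_v$, taken modulo $\sum\dlog\varpi_v$. A section of $\M$ pulls back to a
monomial in $\varpi$ times a unit. Taking the argument of this unit lifts
$\hat\X_{\ge0}=\{\text{all }\varpi_v\ge0\}$ to $\X^{\log}$.

Next let $\alpha=[\tau_1,\tau_2]$. For each cell $\tau\supseteq\tau_2$ take the
cube of those $\varpi$ with all $\varpi_w\in[0,1]$, with $\varpi_w=0$ for
$w\in\tau_2$, and with $\varpi_w=1$ for $w\notin\tau$. Glue these cubes along
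inclusions of cells to get a contractible complex $\Pi_\alpha$. On the cube of
a maximal cell $\sigma$ put
\[
\gamma_j=\prod_{w\in\sigma}\varpi_w^{m_j(w-v_\alpha)},\qquad
w-v_\alpha\in\Lambda_\sigma\subseteq N_\alpha .
\]
The exponents are non-negative, and $\gamma_{j_a(\sigma)}=1$. Let
$\mathbb{A}_\alpha$ be the smooth affine toric variety with monomials $y^p$,
$p\in M_\alpha$, whose cone is spanned by the $-e_i$. Write $D_i$ for its toric
divisors. Let $Y_\alpha\to\Pi_\alpha$ be the family of closures in
$\mathbb{A}_\alpha$ of
\[
\sum_{j\in J_a}\gamma_jy^{m_j}=1,\qquad a\in\Br(\alpha).
\]
In coordinates these equations read
$\prod_{i\in I_a}x_i=\sum_j\gamma_jy^{n_j}$, so the family is smooth. For
$\beta\ge\alpha$, $Y_\beta$ is the part of $Y_\alpha$ over $\Pi_\beta$ which
avoids the $D_i$ with $i\notin I_a(\beta)$. Put
\begin{equation}\label{zy}
z^p=y^p\prod_{w\in\sigma}\varpi_w^{p(w-v_\alpha)}.
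\end{equation}
For $p$ vanishing on $\tau_2$ this defines a map to $X_{\tau_2}$. Together with
$\theta=\arg y/2\pi$, it gives a map $Y_\alpha\to S_\alpha$. \qed
\end{construction}

\begin{proposition}\label{smooth}
The maps $Y_\alpha\to S_\alpha$ induce isomorphisms in cohomology. The
compositions $Y_\alpha\to X$ lift compatibly to maps
$Y_\alpha\to\hat\X_{\ge0}$, which preserve $\varpi$ and are local isomorphisms
on its fibres.
\end{proposition}

\proof Both $Y_\alpha$ and $S_\alpha$ are locally products along the boundary
of $\check\tau_2$. For $Y_\alpha$ this is smoothness of the family. For
$S_\alpha$ it holds because the divisors $f_{a,\sigma}=0$ meet each other
transversally on each stratum. So we may restrict to $\Int\check\tau_2$. There
$Y_\alpha$ is the product of a contractible space with the variety
$\{\prod_{I_a}x_i=f_{a,\sigma}\}$. The product map $\CC^{I_a}\to\CC$ retracts,
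fibre by fibre, onto the locus where the $|x_i|$ are equal. Retract also the
remaining coordinates along the fibres over $X_{\tau_2}$ to modulus one. What
is left is $S_\alpha$ over $\Int\check\tau_2$.

For the second statement, note that $Y_{[\tau_1,\tau]}$ is open in
$Y_{[\tau,\tau]}$. So let $\alpha=[\tau,\tau]$. Work over the cube of $\sigma$,
and allow its coordinates to be complex. Over $\X\setminus Z$, a point of
$\hat\X$ with given $\varpi$ is specified by the values of the units attached
to sections of $\M$. So \eqref{zy} defines the lift there, and identifies both
vertical tangent bundles with the log tangent bundle.

Over $\Int X_\tau$, the toric model shows that the fibres of $\hat\X$ with
$\varpi_v=0$ for all $v\in\tau$ are given by $\prod_{I_a}x_i=f_{a,\sigma}$. So
the lift extends over $\Int X_\tau$ as a local isomorphism on fibres. Since $Z$
contains no stratum, the remaining locus has codimension at least two. As
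$\hat\X\to\X$ is affine, the lift extends by Hartogs' theorem. Its Jacobian
along the fibres cannot vanish only in codimension two. Compatibility holds
away from $Z$, and so everywhere. \qed

\medskip
We let $Y$ be the colimit of the $B_c\times Y_{\alpha_c}$.

\section{$K$-theory of mirror pairs}

\subsection{Local calculations}

\begin{construction}
A \emph{marking} of $\alpha$ is a pair of sets $(P,Q)$ with
$P\cup Q=\Br(\alpha)$. Over $B_\alpha$ it defines a family of closed subgroups
of $V$,
\[
G=G(P,Q)=\sum_{a\in P}A_{a,\RR}+
\{x\in\Lambda_\sigma\mid\check A_a(x)=0\text{ for }a\in Q\}.
\]
A change of the maximal cell $\sigma$ moves $x$ by an element of
$\sum_{a\notin Q}A_{a,\RR}$, so it does not affect $G$. Let
$O(P,Q)\subseteq V/G$ be the open set where
\begin{equation}\label{small}
|m_j-m_{j'}|<1/2\quad\text{for all }a\in Q\text{ and }j,j'\in J_a.
\end{equation}

Consider a point of $B_\alpha\times S_\alpha$ such that, for each $a\in Q$, the
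angles $m_j(\theta)$, $j\in J_a$, lie in an open half circle. Then the sums
\eqref{phase} with $a\in Q$ are positive. So $\theta$ has a lift
$x\in N_{\alpha,\RR}$ satisfying \eqref{small} and
$\min_{J_a}m_j(x)\le0\le\max_{J_a}m_j(x)$ for $a\in Q$. Its class in $V/G$ is
well defined, since every branch not in $Q$ lies in $P$. We obtain a proper map
from an open subset of $B_\alpha\times S_\alpha$ to $O(P,Q)$, and thus a
homomorphism
\begin{equation}\label{pmap}
C_0(O(P,Q))\longrightarrow C(B_\alpha\times S_\alpha).
\end{equation}

Now let $(P',Q')$ be a marking of $\beta\ge\alpha$ with $P'\subseteq P$ and
$Q'\subseteq Q$. Over $B_\alpha\cap B_\beta$ we have
\begin{equation}\label{span}
V/G\longleftarrow V/(G\cap G')\longrightarrow V/G'.
\end{equation}
Take $\sigma$ in $\beta$. Then $G=A_\RR+C$ and $G'=A'_\RR+C'$, for saturated
sublattices $A'\subseteq A\subseteq C\subseteq C'$ of $\Lambda_\sigma$, and
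$G\cap G'=A'_\RR+C$. So the left map is proper, the right map is a covering,
and these diagrams compose by fibre product.

The covering is injective on the preimage of $O(P,Q)$, since an integer of
absolute value less than one is zero. It embeds this preimage in $O(P',Q')$.
Pulling back and extending by zero gives $C_0(O(P,Q))\to C_0(O(P',Q'))$. These
maps are compatible with \eqref{pmap}. \qed
\end{construction}

\begin{lemma}\label{annihilator}
The annihilator $G(P,Q)^\perp=\{q\in V^*\mid q(G)\subseteq\ZZ\}$ is the group
$\check G(Q,P)$ of the Legendre dual.
\end{lemma}

\proof Identify $V_b$ with $\Lambda_{\sigma_0,\RR}$ and $V_b^*$ with
$\Lambda_{v_0,\RR}^*$. The pairing is then the standard one, composed with an
automorphism of $\Lambda_\RR$ in
$1+\bigoplus_a(\check A_a\otimes A_a)_\RR$. This automorphism preserves $G$,
because each $a$ lies in $P$ or in $Q$. For the standard pairing the claim can
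be read off from \eqref{split}. \qed

\begin{lemma}\label{stalk}
Over each $b\in B_\alpha$, the maps \eqref{pmap} induce an equivalence
\[
\hocolim_{(P,Q)}K(O(P,Q)_b)\longrightarrow K(S_\alpha).
\]
\end{lemma}

\proof The construction makes sense for any weights $\mu_v$ on the vertices of
$\alpha$. By homotopy invariance we may put all the weight on $v_0$. Write
$\bar A$ for the torus $A\otimes\RR/\ZZ$ of a lattice $A$, and $T_a$ for the
torus of $\check A_a^*$. Then $S_\alpha$ is the quotient of
$\check\tau_2\times\bar\Lambda$ which collapses the orbits of $\bar A_a$ where
the $a$-th sum \eqref{phase} vanishes.

Let $W_a\subseteq T_a$ be the closed set where the angles $m_j$ do not lie in
an open half circle, and let $O_a$ be its complement. Let $R_a$ be
$\bar A_a\times T_a$ with $\bar A_a$ collapsed over $W_a$. By \eqref{split},
forgetting $r$ gives a map
\[
S_\alpha\longrightarrow\bar\Lambda'\times\prod_aR_a .
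\]
We claim that it is an isomorphism in cohomology.

First, the map $(r_j)$ from $\check\tau_2$ to the product of the simplices
$\Sigma_a$ on the $J_a$ has acyclic fibres. Indeed, on interiors it is a linear
surjection in logarithmic coordinates. Each point of $\prod\Sigma_a$ has a
basis of open neighbourhoods whose traces on the interior are convex in these
coordinates. Their preimages are manifolds with boundary whose interiors are
convex, so they are contractible. We may therefore replace $\check\tau_2$ by
$\prod\Sigma_a$. Each fibre of our map is then a product over $a$. Over $O_a$
the factor is $\Sigma_a$. Over $W_a$ it is $\Sigma_a\times\bar A_a$, with
$\bar A_a$ collapsed over a non-empty convex set. Both are contractible, which
proves the claim.

A marking is a choice, for each $a$, among $a\in P\setminus Q$, $a\in P\cap Q$
and $a\in Q\setminus P$. Accordingly $O(P,Q)$ is the product of $\bar\Lambda'$
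with factors $T_a$, $O_a$ or $\bar A_a\times O_a$. By the K\"unneth theorem it
remains to see that
\[
\begin{matrix}
K(O_a)&\longrightarrow&K(T_a)\\
\downarrow&&\downarrow\\
K(\bar A_a\times O_a)&\longrightarrow&K(R_a)
\end{matrix}
\]
is a homotopy pushout. This holds because both rows have cofibre $K(W_a)$. \qed

\subsection{Global calculations}

To glue, we need the comparison of $V/G$ with $V^*/G^\perp$ to be functorial.
Recall that a \emph{proper correspondence} between two $C^*$-algebras is a
Hilbert module over the second on which the first acts by compact operators.
The bicategory of proper correspondences is the localization of the category of
$C^*$-algebras at corner embeddings \cite{Me}. Hence the $K$-theory spectrum is
a homotopy coherent functor on it. The diagram \eqref{span} gives a proper
correspondence from $C_0(V/G)$ to $C_0(V/G')$, by completing
$C_c(V/(G\cap G'))$ in the $\ell^2$-norm along the covering.

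We use the partially ordered set of triples $(c,P,Q)$, where $c$ is a non-empty
chain and $(P,Q)$ is a marking of $\alpha_c$. Along its arrows $c$ grows, while
$P$ and $Q$ shrink. All spaces are taken over $B_c$. For a functor
$\mathcal{F}$ from this set to spectra, put
\[
\langle\mathcal{F}\rangle=\holim_c\hocolim_{(P,Q)}\mathcal{F}(c,P,Q).
\]
The inner term is functorial in $c$, by intersecting markings with the
surviving branches.

\begin{proposition}\label{assemble}
For any real vector bundle $W$ on $B$, there is an equivalence
$K(W\times_BS)\simeq\langle K(W\times_BV/G)\rangle$.
\end{proposition}

\proof By Proposition~\ref{descent}, the left side is
$\holim_cK(W|_{B_c}\times S_{\alpha_c})$. The $B_c$ are contractible, so by
Lemma~\ref{stalk} this is $\langle K(W\times_BO(P,Q))\rangle$. The inclusions
$O(P,Q)\subseteq V/G$ form a natural transformation of correspondences. Each of
them is the product of a torus with the inclusion of an open convex set in a
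vector space. So each is an equivalence on $K$-theory. \qed

\begin{proposition}\label{fourier}
The functors $K(V^*\times_BV/G)$ and $K(V^*/G^\perp)$ are equivalent, where the
second is defined by the diagrams \eqref{span} of the Legendre dual.
\end{proposition}

\proof Let $w\in V$ act on $V/G\times[0,1]$ by
$(x,\hbar)\mapsto(x+\hbar w,\hbar)$, and form the fibrewise crossed product.
The maps \eqref{span} are equivariant, so this is a functor to correspondences.
Evaluation at $\hbar=0$ and $\hbar=1$ gives natural transformations to
\[
C_0(V^*\times_BV/G)\qquad\text{and}\qquad C_0(V/G)\rtimes V.
\]
Before taking crossed products, the evaluations are homotopy equivalences.
Connes' Thom isomorphism $K_*(\mathcal{A}\rtimes\RR^n)\cong
K_{*+n}(\mathcal{A})$ is natural in $\mathcal{A}$ \cite{Co1}. So both
transformations are equivalences on $K$-theory.

The completion of $C_c(V)$ is a Morita equivalence from $C_0(V/G)\rtimes V$ to
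$C^*(G)=C_0(V^*/G^\perp)$. We check that it is natural, normalizing all Haar
measures by the lattices. Since $G^\perp\cap G'^\perp=(G+G')^\perp$, the Fourier
transform turns the correspondence of the Legendre dual into the completion of
$C_c(G+G')$, with $G$ and $G'$ acting by translation. So the two compositions
from $C_0(V/G)\rtimes V$ to $C^*(G')$ are completions of spaces of functions on
\[
(V\times G')/(G\cap G')\qquad\text{and}\qquad(V\times(G+G'))/G.
\]
The inclusion $G'\subseteq G+G'$ identifies these groups, together with their
actions. For a composition of arrows, all identifications are induced by
inclusion and addition in $V$. So the coherence diagrams commute. \qed

\medskip
\emph{Proof of Theorem~\ref{main},(1).} Apply Proposition~\ref{assemble} to $B$
with $W=V^*$, and to the Legendre dual with $W=0$. Using
Lemma~\ref{annihilator}, Proposition~\ref{fourier} and the Thom isomorphism of
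the spin bundle $V^*$, we obtain
\[
\Phi:K^*(X)\cong K^*(S)\cong K^{*+n}(V^*\times_BS)\cong K^{*+n}(\check S)
\cong K^{*+n}(\check X).
\]
Where there are no branches, $G$ is the lattice $\Lambda$, and the construction
is the usual transform between dual tori. \qed

\subsection{The Chern character}

We need a formula for $\Phi$ only on the part coming from the markings
$(\emptyset,\Br(\alpha))$, for which $G=C_\alpha$.

Let $\tilde O\subseteq V$ be the open set where \eqref{small} holds for all
branches of $\alpha(b)$. Let $O$ be its quotient by $\shC$. It is a connected
oriented $2n$-manifold, and over $B_c$ it is open in
$O(\emptyset,\Br(\alpha_c))$. As in \eqref{pmap}, an open subset of $S$ maps
properly onto $O$. The fibres are the polytopes $\check\tau_2$. So there are
maps
\[
H^*_c(O)\to H^*(X),\qquad H^*(X)\to H^*(O).
\]
We suppress the first from the notation, and write the second as
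$\xi\mapsto\xi|_O$.

Let $\check T$ be the dual of $\shC$, that is, the space over $B$ with fibres
$\Hom(C_{\alpha(b)},\RR/\ZZ)$. The markings $(\Br(\alpha),\emptyset)$ of the
Legendre dual give a map $\check S\to\check T$. A $\shC$-form is the same thing
as a fibrewise invariant form on $\check T$. In this way every closed
$\shC$-form defines a class in $H^*(\check X,\CC)$.

Choose a map $\theta:O\to O$ over $B$, of the form $x\mapsto x+u(x)$ with
$u(x)\in V$, which near any point over $b$ takes values in the subtorus
$C_{\alpha(b)}\otimes\RR/\ZZ$. Locally a linear projection does this. The
condition on $u$ is affine, so a partition of unity gives a global choice. Then
$d\theta$ is a one-form with values in $\shC\otimes\RR$. For a compactly
supported form $\kappa$ on $O$, define the $\shC$-form
\[
\hat\kappa=\int_{O/B}\kappa\wedge e^{d\theta}.
\]

\begin{proposition}\label{index}
The map $\kappa\mapsto\hat\kappa$ is an isomorphism
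$H^n_c(O,\CC)\to\bigoplus_pH^p(B,\bigwedge^p\shC\otimes\CC)$. After composing
$\Phi$ with a sign and with conjugation of bundles if necessary, we have
$\Phi_\CC(\kappa)=\hat\kappa$.
\end{proposition}

\proof The map comes from a morphism of complexes of fine sheaves on $B$. On the
cohomology of a stalk, it is integration over a convex set followed by the
Fourier transform on the torus $C_{\alpha(b)}\otimes\RR/\ZZ$. This is an
isomorphism, and counting degrees gives the first claim.

Consider the groupoid of triples $(x,w,\hbar)$ with $x\in O_b$, $w\in V_b$ and
$x+\hbar w\in O_b\subseteq V_b/C_{\alpha(b)}$. Over $B_c$ it is an open
subgroupoid of the one used in Proposition~\ref{fourier}. At $\hbar=1$ it is
the fibrewise fundamental groupoid of $O$. The space $\tilde O$ makes this
groupoid equivalent to $\shC$, whose $C^*$-algebra is $C(\check T)$. These inclusions are
compatible as $c$ varies. So on classes coming from $O$, the map $\Phi$ is the
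Thom isomorphism, followed by the resulting map
\[
K^*(V^*\times_BO)\longrightarrow K^*(\check T)
\]
and by pull-back to $\check S$.

This map is the tangent groupoid form of the analytic index (\cite{Co2},
\S II.5) for the family $O\times_B\check T\to\check T$, with coefficients in the
Poincar\'e line bundle. That bundle has Chern form $\pm d\theta$. The index
theorem for compactly supported symbols \cite{CS} now gives
\[
\Phi_\CC(\kappa)=\pm\int_{O/B}\kappa\wedge e^{\pm d\theta},
\]
since the characteristic classes of $V$ disappear by Lemma~\ref{pontryagin}. In
degree $n$, the two signs are removed as stated. \qed

\section{The Gamma class of the mirror}

\begin{theorem}\label{chern}
In $H^*(\check X,\CC)$ we have $L=s_0$ and
\[
\ch(T_{\check X})=n+\sum_a\Big(\sum_{j\in J_a}(e^{s_j}-1)
-\big(e^{\sum_{j\in J_a}s_j}-1\big)\Big).
\]
In particular $c_1(\check X)=0$ and $\hG_{\check X}=F$.
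\end{theorem}

The right side is a global $\shC$-form for the same reason as $F$.

\proof \emph{Step 1. The polarization.}
Let $\vartheta_v$ be the section of the polarization given by a vertex $v$.
With the convention of Lemma~\ref{lattice},(4),
$\vartheta_v/\vartheta_{v'}$ is the monomial with exponent $v'-v$. The phase of
$\vartheta_{v_\alpha}$ trivializes the line bundle on $\check S$ over
$U_\alpha$. Averaging these trivial connections with the $\chi_\alpha$ gives
the Chern form $-d\sum\chi_\alpha v_\alpha=s_0$.

\smallskip
\emph{Step 2. Reduction to the smooth model.}
By Propositions~\ref{descent} and \ref{smooth}, we may compute with compatible
forms on the pieces of $\check Y$, the space $Y$ of the Legendre dual. Since
$\varpi$ is a submersion, the lift of any compact subset can be deformed into
the locus where all $\varpi$ are positive. So $T_{\check X}$ corresponds to the
vertical tangent bundle $T$ of the families $\check Y_\alpha$.

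The roles of the labels are now reversed. The monomials are $y^p$ with
$p\in N_\alpha$, the divisors are the $D_j$, and the equations are
$\sum_{i\in I_a}\gamma_iy^{e_i}=1$. Let $L_j=\O(D_j)$, with canonical section
$1_j$, and let $\shN_a=\bigotimes_{j\in J_a}L_j$. If $E_\alpha$ is the tangent
bundle of the ambient toric variety, then
\begin{equation}\label{normal}
0\to T\to E_\alpha\to\bigoplus_a\shN_a\to0.
\end{equation}
Here $L_j\subseteq E_\alpha$, with $1_j$ the invariant vector field $m_j$. The
invariant vector fields killed by all $\phi_j^\alpha$ span a trivial complement
to $\bigoplus L_j$.

Suppose $a$ dies in $\beta\ge\alpha$. Then over $U_\beta$ the vector field
$m_a(b)$ defines a splitting $\shN_a\to E_\alpha$. Indeed, if $I_a(\beta)$ is a
singleton, no $1_j$ with $j\in J_a$ vanishes. If $J_a(\beta)=\{j\}$, then
$L_j\to\shN_a$ is an isomorphism. So we have
\begin{equation}\label{dead}
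E_\alpha=E_\beta\oplus\bigoplus_{a\text{ dying}}\shN_a,
\end{equation}
and the two sequences \eqref{normal} differ by the identity maps of these
$\shN_a$.

\smallskip
\emph{Step 3. Connections.}
Over $U'_\alpha$, define a connection on $L_j$ by
\[
\nabla_j1_j=-\langle\phi_j,\dlog y\rangle1_j.
\]
The divisor $D_{j'}$ meets the fibre over $b$ only if $j'\in J_a(b)$ and
$|I_a(b)|\ge2$. So $\nabla_j$ is regular by Construction~\ref{roots},(i). Its
Chern form is $s_j$, with $\dlog y/2\pi\ii$ in place of the angular forms. This
replacement does not change the class of a closed $\shC$-form, because the
functions $\log|y^p|$, $p\in\shC$, are single-valued. Give $\shN_a$ the tensor
product connection. Let $\nabla^\alpha$ on $E_\alpha$ be the sum of the
$\nabla_j$ and the trivial connection on the complement.

Choose a partition of unity $\chi'_\beta$ subordinate to the $U'_\beta$. Near a
point $b$, let $\alpha$ and $\beta$ be the smallest and largest intervals whose
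supports contain $b$. Extend each $\nabla^\gamma$, $\alpha\le\gamma\le\beta$, to
$E_\alpha$ by \eqref{dead}, and put $\nabla=\sum\chi'_\gamma\nabla^\gamma$.
Average splittings of \eqref{normal} in the same way, and fix a connection on
$T$. The Chern-Simons form comparing $(E_\alpha,\nabla)$ with
$T\oplus\bigoplus\shN_a$ is unchanged by adding a common summand $\shN_a$. So it
is globally defined, and $\ch(T)$ is represented by the local forms
\[
\ch(E_\alpha,\nabla)-\sum_a\ch(\shN_a).
\]

\emph{Step 4. The curvature.}
Let $J^+$ consist of the labels of $\beta$, together with the $j$ such that
$J_a(\beta)=\{j\}$ for some $a$. For $j\notin J^+$, the section $1_j$ has no
zeros near $b$, and it is flat. Indeed, by Construction~\ref{roots},(ii), either
$\phi_j=0$, or $\phi_j$ is a multiple of $e_i$ with $I_a(\beta)=\{i\}$. In the
latter case $y^{e_i}=1$.

It follows that each $\nabla^\gamma$ preserves $L_j$ for $j\in J^+$, and induces
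$\nabla_j$ on it. If the branch of $j$ dies in $\gamma$, this uses $m_a(b)=m_j$
and the flatness of the other $1_{j'}$ in that branch. The quotient
$E_\alpha/\bigoplus_{J^+}L_j$ is trivialized by invariant vector fields. On it,
$\nabla^\gamma$ differs from the trivial connection by terms
$-dm_a(b)\otimes e_i$, coming from branches with $I_a(\gamma)=\{i\}$ and
$|J_a(\beta)|\ge2$. These terms take values in the span of the $\check A_a$ of
such branches, and they kill that span. So $\nabla$ has nilpotent curvature on
the quotient. Therefore
\[
\ch(E_\alpha,\nabla)=\operatorname{rank}E_\alpha+\sum_j(e^{s_j}-1),
\]
which gives the formula. The last assertion follows because $\log\hG$ is a
linear expression in the components of the Chern character. \qed

\section{Periods and the integral structure}

Put $R=-\log t$. We call a quantity \emph{negligible} if it is $O(R^{-k})$ for
all $k$, and we write $\approx$ for equality up to negligible terms.

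\subsection{Real periods}

Choose functions $l_w\ge0$ on $B$, one for each vertex, with $\sum l_w=1$ and
$b=\sum_wl_w(b)w$ on each cell. We take them linear on the barycentric
subdivision, giving equal weights to the vertices of a cell at its barycentre.
There is $\varepsilon>0$ such that $l_w\ge\varepsilon$ on $B_{[\tau_1,\tau_2]}$
for all $w\in\tau_2$.

On $U'_\alpha$ put $\eta(b)=v_\alpha-b\in\Lambda_{\sigma,\RR}\subseteq
N_{\alpha,\RR}$, where $b\in\sigma$. This does not depend on $\sigma$. We have
\begin{equation}\label{gap}
\max_{j\in J_a}m_j(\eta)=0,\qquad
m_j(\eta)\le-\varepsilon\quad\text{for }j\notin J_a(b).
\end{equation}
Define
\[
u=R\eta-\sum_a\log\Big(\sum_{j\in J_a}e^{Rm_j(\eta)}\Big)e_a(b).
\]
Then $z=e^u$ is a positive solution of \eqref{pants}. By \eqref{gap}, condition
\eqref{admissible} holds up to negligible terms. So for a $\Xi$-form $\xi$, the
form $\xi(du)$ is defined on $B$ up to negligible terms.

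\begin{proposition}\label{real}
For every closed $\Xi$-form $\xi$ of total degree $n$,
\[
\int_B\xi(du)\approx\int_B\big(Fe^{Rs_0}\cdot\xi\big)_0.
\]
\end{proposition}

\proof \emph{Step 1. Averaging tropical hypersurfaces.}
Put $\rho=\sqrt R$. Choose a non-decreasing, left continuous step function
$g:(-\infty,0]\to[0,1]$ with finitely many steps, which vanishes on
$(-\infty,-\rho]$ and satisfies $|g(x)-e^x|\le e^{-\rho}$. For a finite set $J$
let
\[
K_J=\Big\{x\in\RR_{\le0}^J\Bigm|\sum_jg(x_j)\le1\Big\},\qquad
h_J(x)=\min\{h\mid x-(h,\dots,h)\in K_J\}.
\]
Then $h_J(x)\approx\log\sum e^{x_j}$ uniformly. The set $K_J$ is a finite union
of boxes. So there is a unique finitely supported signed measure $\nu_J$ on
$[-\rho,0]^J$ with
\[
\mathbf 1_{K_J}=\sum_k\nu_J(k)\mathbf 1_{\{x\le k\}}.
\]
Letting $x_j\to-\infty$ shows that $\nu_J$ projects to $\nu_{J\setminus j}$, and
$\nu_{\{j\}}$ is the unit mass at $0$. Restricting to a line in the direction
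$(1,\dots,1)$ shows that for every function $\psi$,
\begin{equation}\label{average}
\psi(h_J(x))=\sum_k\nu_J(k)\,\psi\big(\max_j(x_j-k_j)\big).
\end{equation}

\emph{Step 2. The moments of $\nu_J$.}
We claim that $\sum_k\nu_J(k)e^{k\cdot s}\approx F_J(s)$, coefficient by
coefficient. For $s_j>0$ the left side equals
$\prod s_j\int_{K_J}e^{x\cdot s}dx$. If $g$ is replaced by the exponential, this
is Dirichlet's integral, with value $F_J(s)$. In either case put
$\Theta_{J'}=\sum_{J''\subseteq J'}(-1)^{|J''|}\mathbf 1_{K_{J''}}$ on
$\RR_{\le0}^{J'}$. By inclusion and exclusion, as in \cite{AGIS}, the expression
becomes
\[
\sum_{J'\subseteq J}\ \prod_{j\in J'}(-s_j)\int\Theta_{J'}(x)e^{x\cdot s}dx .
\]
For $g$, the function $\Theta_{J'}$ is supported in $[-\rho,0]^{J'}$. For the
exponential, let $x_j$ be the smallest coordinate. Then $\Theta_{J'}(x)\neq0$
forces some partial sum of the other $e^{x_{j'}}$ to lie within $e^{x_j}$ of $1$.
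This confines the other coordinates to a set of measure
$O((1+|x_j|)^{|J|}e^{x_j})$. So all moments of $\Theta_{J'}$ converge, and the
complement of $[-\rho,0]^{J'}$ contributes negligibly. Inside this cube, the two
versions of $\Theta_{J'}$ differ on a set of negligible measure. This proves the
claim.

\smallskip
\emph{Step 3. A homotopy.}
On $U'_\alpha$ let $\nu=\bigotimes_a\nu_{J_a}$, and put
\begin{align*}
u'&=R\eta-\sum_ah_{J_a}\big((Rm_j(\eta))_j\big)\,e_a(b),\\
u^k_1&=R\eta-\sum_a\max_{j\in J_a}\big(Rm_j(\eta)-k_j\big)\,e_a(b),\\
u^k_0&=R\phi_0+\sum_jk_j\phi_j.
\end{align*}
The functions $u,u'$ are negligibly far apart, and they have Lipschitz constants
$O(R)$. Integrating by parts, with a fixed partition of unity, gives
$\int_B\xi(du)\approx\int_B\xi(du')$. The form $\xi(du')$ is polynomial in the
$h_{J_a}$ and their differentials. Apply \eqref{average} and its derivative to
one branch at a time. This gives
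\[
\xi(du')=\sum_k\nu(k)\,\xi(du^k_1).
\]

Let $u^k$ be the linear homotopy from $u_0^k$ to $u_1^k$. For large $R$,
\eqref{gap} shows that near $b$ the maxima are attained in $J_a(b)$. Suppose
$|I_a(b)|\ge2$. By Construction~\ref{roots},(i), $u_0^k$ then lies at the apex of
the cone
\[
\max_{j\in J_a(b)}(m_j-k_j)=0,
\]
and $u_1^k$ lies on this cone. So the whole homotopy lies on it, and
\eqref{admissible} holds. Hence $\sum_k\nu(k)\xi(du^k)$ is a closed form on
$U'_\alpha\times[0,1]$.

These forms agree over $U'_\alpha\cap U'_\beta$ for $\beta>\alpha$, by
Construction~\ref{roots},(ii). Indeed, $u^k$ does not depend on $k_j$ for
$j\notin J_a(\beta)$, so we may project $\nu$ along these variables. If
$J_a(\beta)=\{j\}$, the projected measure sets $k_j=0$, and the branch
contributes nothing. If $I_a(\beta)=\{i\}$, the branch contributes only
multiples of $e_i$, which are divided out.

Stokes' theorem on $B\times[0,1]$ now gives
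\[
\int_B\xi(du')=\int_B\sum_k\nu(k)\,\xi(du_0^k)
=\int_B\Big(\sum_k\nu(k)e^{Rs_0+\sum k_js_j}\cdot\xi\Big)_0.
\]
Step 2 finishes the proof. \qed

\subsection{Periods of logarithmic forms}

Let $\xi_t$ be a section of $\shH^n$. By (B), its value at $0$ is represented by
a barycentric cocycle of constant invariant forms. Put
$\chi_\tau=\sum_{\tau'}\chi_{[\tau,\tau']}$. The cells $\tau$ with
$b\in\operatorname{supp}\chi_\tau$ form a flag lying between the two ends of
$\alpha(b)$. So multiplying the cocycle by the Whitney forms of the partition of
unity $\chi_\tau$ gives a closed $\Xi$-form $\xi$.

\begin{lemma}\label{period}
For every closed compactly supported $n$-form $\kappa$ on $O$,
\[
\int_O\kappa\wedge\xi_t|_O\approx\int_O\kappa\wedge\xi(du+2\pi\ii\,d\theta).
\]
\end{lemma}

\proof Put
\[
\varpi_w=t^{l_w(b)},\qquad
\varpi^0_w=\max(0,t^{l_w(b)}-t^\varepsilon)/(1-t^\varepsilon).
\]
These functions and their first derivatives differ negligibly. We have
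$\prod\varpi_w=t$ and $\varpi^0(b)\in\Pi_{\alpha(b)}$. Define $\iota_0:O\to Y$
over $\varpi^0$ by
\[
\log y=2\pi\ii\,\theta-\sum_a\log\Big(\sum_{j\in J_a}\gamma_j(\varpi^0)\Big)e_a(b).
\]
This is compatible with the inclusions $Y_\beta\subseteq Y_\alpha$, so it is
continuous. The composition of $\iota_0$ with $Y\to S$ and the projection to $O$
is $\theta$, which is homotopic to the identity. So $\iota_0$ induces the map
$H^*(X)\to H^*(O)$.

We restrict to a compact neighbourhood of the support of $\kappa$. The image of
$\iota_0$ in $\hat\X_{\ge0}$ lies in a compact set independent of $t$. Fix an
Ehresmann connection for the submersion $\varpi$, and transport along the segment
from $\varpi^0$ to $\varpi$. We get a map $\iota_t$ to $\hat\X_{\ge0}$ which lies
over $X_t$. It is homotopic to $\iota_0$, and negligibly close to it together
with its first derivatives.

Represent $\xi_t$ by a \v Cech cocycle in $\Omega^\bullet$ on a Stein cover. A
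smooth partition of unity turns it into a closed relative logarithmic form
$\omega$ on $\hat\X_{\ge0}$. Then $\xi_t|_O$ is represented by $\iota_t^*\omega$.
For any logarithmic form, let $\operatorname{ev}$ denote pull-back by $\iota_0$,
with $\dlog\varpi_w$ replaced by $-R\,dl_w$. Since
$d\varpi_w^0\approx-R\varpi_w^0dl_w$, this operation is independent of local
coordinates and commutes with $d$, up to negligible terms. Clearly
$\iota_t^*\omega\approx\operatorname{ev}(\omega)$.

The operation $\operatorname{ev}$ extends to the \v Cech complex of the
barycentric resolution, by multiplying also with the Whitney forms of the
$\chi_\tau$. To see this, suppose the Whitney form of
$\tau_0\subsetneq\dots\subsetneq\tau_q$ is non-zero near $b$. Then
$[\tau_0,\tau_q]\le\alpha(b)$, so $\iota_0$ lies over $X_{\tau_q}$. For a vertex
$v$ of $\alpha(b)$, the corresponding term of the resolution lies in
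$\bigwedge\Lambda_v^*\otimes\O_{X_{\tau_q}}$. So it pulls back by \eqref{zy} to
the open torus of $Y_{\alpha(b)}$, where $\iota_0$ takes its values. This
pull-back is independent of $v$, and compatible with the differentials, because
this is so on the dense set lying over $X_0\setminus Z$.

On $X_0$, our \v Cech cocycle differs from the constant cocycle by a fixed
coboundary. Applying $\operatorname{ev}$ and integrating against $\kappa$, we may
therefore replace it by the constant cocycle. By \eqref{zy},
$\operatorname{ev}(\dlog z)\approx du+2\pi\ii\,d\theta$. This gives the result. \qed

\subsection{The holomorphic volume form}\mbox{}

\emph{Proof of Theorem~\ref{main},(2).} Let $(2\pi\ii)^{\deg/2}$ act as
$(2\pi\ii)^p$ on $p$-forms with values in $\bigwedge^p\shC$. By
Proposition~\ref{index}, there is a class $\kappa_R\in H^n_c(O,\CC)$, polynomial
in $R$, with
\[
(2\pi\ii)^{\deg/2}\hat\kappa_R=F^{-1}e^{-Rs_0}.
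\]
Let $\xi_t$ be any section of $\shH^n$. Use Lemma~\ref{period}, integrate along
the fibres of $O$, and apply Proposition~\ref{real} to each coefficient of the
resulting polynomial in $R$. We find
\[
\int_O\kappa_R\wedge\xi_t|_O
\approx\int_B\big((2\pi\ii)^{\deg/2}\hat\kappa_R\cdot\xi\big)(du)
\approx\int_B\xi_0.
\]
Since $H^{2n}_c(O,\CC)$ is one-dimensional, there is a constant $c_1$ with
\[
\int_X\kappa_R\cup\xi_t\approx c_1\int_B\xi_0.
\]

On the other hand, $\Omega_t\cup\xi_t$ is a section of the line bundle
$\shH^{2n}=R^nf_*\Omega^n$. The residue vanishes on this bundle, so integration
extends over $t=0$ as a nowhere vanishing functional. At $t=0$, the product with
$\Omega_t$ factors through an isomorphism from $H^n(X_0,\O)=H^n(B,\CC)$. Hence
\[
\int_X\Omega_t\cup\xi_t=c_2\int_B\xi_0+O(t),\qquad c_2\ne0.
\]

As the residue is nilpotent, the matrix relating a frame of $\shH^n$ to a flat
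frame is polynomially bounded in $R$, and so is its inverse. By Poincar\'e
duality, $c_1[\Omega_t]\approx c_2\kappa_R$. Now integrate over the torus $O_b$,
for a point $b$ with $\alpha(b)=[v,\sigma]$. The integral of $\kappa_R$ is the
constant term of $\hat\kappa_R$, which is $1$. That of $\Omega_t$ is
$(2\pi\ii)^n+O(t)$. So $c_2=(2\pi\ii)^nc_1$, and
\[
[\Omega_t]\approx(2\pi\ii)^n\kappa_R.
\]
By Proposition~\ref{index} and Theorem~\ref{chern}, this is the asserted formula,
with a negligible error. In a flat frame, the coordinates of $\Omega_t$ are
polynomials in $\log t$ of degree at most $n$, with holomorphic coefficients. So
a negligible error is in fact $O(t|\log t|^n)$. \qed

\medskip
\emph{Proof of Theorem~\ref{main},(3).} We have
$K_n(X)/\tors=\Hom(K^n(X),\ZZ)$. The period of $\Omega_t$ over such a class is
its value on $\ch^{-1}[\Omega_t]$. Define
\[
C_E(x)=(-1)^n\chi\big(\check X,E^\vee\otimes\Phi(x)\big).
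\]
The Euler form on $K^0(\check X)/\tors$ is unimodular, by Poincar\'e duality. So
$E\mapsto C_E$ is an isomorphism.

Write $\hG^*=(-1)^{\deg/2}\hG_{\check X}$. Since $c_1(\check X)=0$, the
reflection formula for the Gamma function shows that the Todd class of $\check X$
is $(2\pi\ii)^{-\deg/2}(\hG_{\check X}\hG^*)$. By (2) and the Riemann-Roch
theorem,
\[
\int_{C_E}\Omega_t=(-1)^n\int_{\check X}t^L\,\hG^*\,(2\pi\ii)^{\deg/2}\ch(E^\vee)
+O(t|\log t|^n).
\]
Applying $(-1)^{\deg/2}$ to the integrand gives the formula of the theorem.

Finally, let $n=3$ and $b_1(X)=0$. The Atiyah-Hirzebruch spectral sequence of a
closed oriented six-manifold degenerates (see \cite{Tr}, \S2). Moreover
$H^1(X,\ZZ)=0$ and $H^5(X,\ZZ)$ is torsion. So $\ch$ identifies $K^1(X)/\tors$
with $H^3(X,\ZZ)/\tors$, and the last assertion follows by duality. \qed

\begin{thebibliography}{AGIS}

\bibitem[AGIS]{AGIS} M.~Abouzaid, S.~Ganatra, H.~Iritani, N.~Sheridan:
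\emph{The Gamma and Strominger-Yau-Zaslow conjectures: a tropical approach to
periods}, Geom. Topol. \textbf{24} (2020), 2547--2602.

\bibitem[Ar]{Ar} H.~Arg\"uz: \emph{Real loci in (log-) Calabi-Yau manifolds via
Kato-Nakayama spaces of toric degenerations}, arXiv:1610.07195.

\bibitem[Co1]{Co1} A.~Connes: \emph{An analogue of the Thom isomorphism for
crossed products of a $C^*$-algebra by an action of $\RR$}, Adv. Math.
\textbf{39} (1981), 31--55.

\bibitem[Co2]{Co2} A.~Connes: \emph{Noncommutative geometry}, Academic Press,
1994.

\bibitem[CS]{CS} A.~Connes, G.~Skandalis: \emph{The longitudinal index theorem
for foliations}, Publ. RIMS \textbf{20} (1984), 1139--1183.

\bibitem[Cox]{Cox} D.~Cox: \emph{The homogeneous coordinate ring of a toric
variety}, J. Algebraic Geom. \textbf{4} (1995), 17--50.

\bibitem[FFR]{FFR} S.~Felten, M.~Filip, H.~Ruddat: \emph{Smoothing toroidal
crossing spaces}, Forum Math. Pi \textbf{9} (2021), e7.

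\bibitem[Gr]{Gr} M.~Gross: \emph{Topological mirror symmetry}, Invent. Math.
\textbf{144} (2001), 75--137.

\bibitem[GS1]{GS1} M.~Gross, B.~Siebert: \emph{Mirror symmetry via logarithmic
degeneration data I}, J. Differential Geom. \textbf{72} (2006), 169--338.

\bibitem[GS2]{GS2} M.~Gross, B.~Siebert: \emph{Mirror symmetry via logarithmic
degeneration data II}, J. Algebraic Geom. \textbf{19} (2010), 679--780.

\bibitem[GS3]{GS3} M.~Gross, B.~Siebert: \emph{From real affine geometry to
complex geometry}, Ann. of Math. \textbf{174} (2011), 1301--1428.

\bibitem[Ho]{Ho} S.~Hosono: \emph{Central charges, symplectic forms, and
hypergeometric series in local mirror symmetry}, in: Mirror symmetry V, Amer.
Math. Soc., 2006.

\bibitem[Ir1]{Ir1} H.~Iritani: \emph{An integral structure in quantum cohomology
and mirror symmetry for toric orbifolds}, Adv. Math. \textbf{222} (2009),
1016--1079.

\bibitem[Ir2]{Ir2} H.~Iritani: \emph{Quantum cohomology and periods}, Ann. Inst.
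Fourier \textbf{61} (2011), 2909--2958.

\bibitem[KKP]{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev: \emph{Hodge theoretic
aspects of mirror symmetry}, Proc. Sympos. Pure Math. \textbf{78} (2008),
87--174.

\bibitem[MR]{MR} V.~Mathai, J.~Rosenberg: \emph{T-duality for torus bundles with
H-fluxes via noncommutative topology}, Comm. Math. Phys. \textbf{253} (2005),
705--721.

\bibitem[Me]{Me} R.~Meyer: \emph{Bicategories of $C^*$-correspondences as
Dwyer-Kan localisations}, arXiv:2508.21601.

\bibitem[NO]{NO} C.~Nakayama, A.~Ogus: \emph{Relative rounding in toric and
logarithmic geometry}, Geom. Topol. \textbf{14} (2010), 2189--2241.

\bibitem[RS]{RS} H.~Ruddat, B.~Siebert: \emph{Period integrals from wall
structures via tropical cycles, canonical coordinates in mirror symmetry and
analyticity of toric degenerations}, Publ. Math. IH\'ES \textbf{132} (2020),
1--82.

\bibitem[RZ]{RZ} H.~Ruddat, I.~Zharkov: \emph{Compactifying torus fibrations
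over integral affine manifolds with singularities}, arXiv:2003.08521.

\bibitem[Tr]{Tr} D.~Treumann: \emph{Complex $K$-theory of mirror pairs},
arXiv:1909.03018.

\bibitem[Ya]{Ya} Y.~Yamamoto: \emph{Lifts of cycles in tropical hypersurfaces
and the Gamma conjecture}, arXiv:2602.08666.

\end{thebibliography}
\end{document}
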